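# Deterministic approximation of the effective conductivity of supercritical percolation at subpolynomial cost

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the cost of computing the homogenized coefficient of a random resistor network on $\mathbb Z^d$ that is not elliptic. The conductances are independent and identically distributed, they may vanish, and the open edges are only assumed to be supercritical. Methods that sample the medium need of the order of $\delta^{-2}$ operations to reach accuracy $\delta$. We show that a deterministic algorithm which knows the law of one conductance reaches this accuracy in $\exp(\ln^{1-1/d+o(1)}(1/\delta))$ bit operations, hence faster than any power of $1/\delta$. This holds in every dimension $d\ge2$ and in the whole supercritical phase. We first construct a random multilevel preconditioner that resolves the bottlenecks of the cluster and has a polylogarithmic condition number. We then evaluate the expectation of the preconditioned iteration by a supersymmetric representation and a recursion over sparse cuts.

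## 1. Main result and structure of the proof

### 1.1. Main result

Let $d\ge 2$, and attach a conductance $\omega_e\ge0$ to each nearest-neighbor edge of $\mathbb Z^d$. We write $\nabla$ for the forward discrete gradient and $A(x)$ for the diagonal matrix with entries $\omega_{x,x+\mathbf e_i}$. An edge is *open* if its conductance is positive. Our hypotheses are as follows:

- **(H1)** the conductances are i.i.d.;
- **(H2)** they take values in $\{0\}\cup[\alpha,1]$ for some $\alpha>0$, and $p:=\mathbb P[\omega_e>0]$ exceeds the bond percolation threshold $p_c(d)$;
- **(H3)** their law is known: $p$ and $\mathbb E[\omega_e^k]$ can be computed to $M$ binary digits in time polynomial in $k+M$.

The main example is Bernoulli percolation with a rational parameter $p>p_c$.

For an integer $L$, let $D=[0,L]^d$ and $X=\{0,\dots,L-1\}^d$. Let $V$ be the space of functions on $\mathbb Z^d$ that vanish outside the interior of $D$. With $h(x)=x_1$, we set
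$$
\mathcal E(u,v)=\sum_{x\in X}\nabla u(x)\cdot A(x)\nabla v(x),\qquad a_L=L^{-d}\min_{v\in V}\mathcal E(h+v),
$$
where $\mathcal E(u)=\mathcal E(u,u)$. The *effective conductivity* is $a_{\rm hom}=\lim_{L\to\infty}\mathbb E[a_L]$. Up to normalization by the density of the infinite cluster, $a_{\rm hom}\mathrm{Id}$ is the homogenized matrix of the network [2].

The cost of approximating $a_{\rm hom}$ has mainly been studied for $p=1$. Gloria and Mourrat [13] analyzed the simulation of the random walk. Their estimates lead to a cost $\delta^{-3}$ for accuracy $\delta$, up to a logarithm when $d=2$. Methods based on the corrector equation are analyzed in [14]. Mourrat [19] reached the cost $\delta^{-2}\ln(1/\delta)$ and proved that an algorithm which only reads a realization of the medium cannot succeed in $o(\delta^{-2})$ operations. See also [17] for the continuum and [12] for variance reduction. Percolation is proposed in [19] as a direction for further work, and a solver for a given realization of the cluster is studied in [16].

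On the deterministic side, the expansion in the contrast is classical [15], but only its first few orders have been evaluated [11]. We know of no published algorithm for percolation with proved cost $o(\delta^{-2})$, nor of a deterministic one with cost polynomial in $1/\delta$.

Our main result is the following.

**Theorem 1.1.** *For each $d\ge2$, there exist a constant $C$ and a deterministic algorithm, depending only on $d$, with the following property. Under (H1)–(H3), there exists $n_0$ such that, for all $n\ge n_0$, the algorithm returns a rational number within $2^{-n}$ of $a_{\rm hom}$ in at most*
$$
\exp\big(C\,n^{1-1/d}(\ln n)^{8d+7}\big)
$$
*bit operations.*

In terms of $\delta=2^{-n}$, the cost is $\delta^{-o(1)}$. This does not contradict the lower bound of [19], because the algorithm uses the law. The same information is available whenever the medium is simulated, as it is in [13].

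### 1.2. Structure of the proof

We define an explicit number $\hat a_n$, show that it is close to $a_{\rm hom}$ (Section 3), and show that it can be computed quickly (Section 4). It is the expectation of an iterative approximation of $a_L$, on a box whose side is exponential in $n$.

Section 2 contains the summation method. Consider a sum of exponentially many terms, each involving at most $N$ dyadic cubes, possibly with high multiplicities. We evaluate it in time roughly $\exp(N^{1-1/d})$. Inclusion–exclusion over sparse cuts was used by Zbarsky [24] to count self-avoiding walks. Related ideas appear in geometric optimization [3, 5]. Here the cubes live on about $n$ scales, and we give them weights that depend on their scale.

The main difficulty is the absence of ellipticity. To see why, note that a box of exponential size contains dangling paths of length comparable to $n$. These produce condition numbers of order $n^2$ relative to the Laplacian, so that even an accelerated iteration would take about $n^2$ steps. With $N=n^2$, the summation method gains nothing.

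We therefore use two nested iterations. The outer one has $n\ln^Cn$ steps and sees the whole medium. Its preconditioner contains an inner iteration, which has polynomially many steps but only visits cubes close to badly connected blocks. These blocks are so rare that we can discard the terms involving more than $n\ln^C n$ of them. Each remaining term is long, but it involves only $n\ln^Cn$ *distinct* cubes. A supersymmetric representation then makes repeated visits to a cube cost only a logarithm in the exponent.

We use the multilevel preconditioner of Bramble, Pasciak and Xu [6] and the framework of subspace corrections [23]. That preconditioner is applied on exponentially fine grids in [4]. Our extension of functions off the cluster is related to the coarsening in [2], and expansions in the density of defects appear in [10, 18].

*Notation.* Distances and diameters refer to the supremum norm, and $Q_m(x)=x+[-m,m]^d$. We write $\|\nabla u\|^2=\sum_{x\in X}|\nabla u(x)|^2$. Constants, including those in $\lesssim$, may depend on $d,p,\alpha$. Those in bounds of the form $n^C$, and in running times, depend only on $d$. Throughout, $n$ is large.

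## 2. Summation over sparse monomials

This section is algebraic and does not involve percolation. Let $J,r,\nu,N$ be positive integers such that $r\le J$, $N\ge n$, and $J,2^r,\nu,N\le n^C$. Let $D=[0,2^J]^d$. The *cell* $x\in\mathbb Z^d$ is the cube $x+[0,1]^d$, and we only consider cells contained in $D$.

A *carrier* is a pair $\lambda=(l,y)$ with $0\le l<J$ and $y\in2^l\mathbb Z^d$. Its *level* is $l$ and its *range* is $D\cap(y+2^l[-12,12]^d)$. Each carrier holds at most $\nu$ variables, which may be commuting or anticommuting. We consider polynomials in all these variables, with coefficients in a commutative ring $\mathbb A$. A carrier is *present* in a monomial if one of its variables occurs in it.

Each carrier comes with an $\mathbb A$-linear functional $\mathcal I_\lambda$ on the polynomials in its variables. This functional maps $1$ to $1$ and odd monomials to $0$. It acts on all polynomials by treating the other variables as constants, and we say that it *integrates* $\lambda$. These operators commute, and $\mathcal I$ denotes their product.

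For each cell $x$ and each $0\le j\le J$, we are given an even polynomial $g_x^j$. With $j^*=\max(j,r)$, we assume the following.

- **(S1)** The carriers present in $g^j_x$ have level at most $j^*$, and their ranges contain the cell $x$. In any product of the $g_x^j$ over distinct cells, each variable has degree at most $n^C$.
- **(S2)** We have $g_x^j=\mathrm{Sub}_j\,g_x^{j-1}$. Here $\mathrm{Sub}_j$ adds to some variables of level $j-1$ a linear combination of variables of the same parity, held by boundedly many nearby carriers of level $j$. It leaves all other variables unchanged.
- **(S3)** Translation by $y\in2^{j^*}\mathbb Z^d$ maps $g_x^j$ to $g_{x+y}^j$ and respects the functionals, provided $D$ and $D-y$ coincide within distance $30\cdot2^{j^*}$ of $x$.

**Theorem 2.1.** *Let $\Pi_N$ delete the monomials in which more than $N$ carriers are present. Given the $g_x^0$, the substitutions and the functionals, one can compute*
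$$
\mathcal I\,\Pi_N\prod_x g_x^J
$$
*with $\exp(CN^{1-1/d}\nu\ln n)$ operations in $\mathbb A$ and as many bit operations.*

*Proof.* The proof has six steps.

*Step 1. Definition of the tables.*

Set $W=48N$. Let $q$ be the least integer with $2^q>W$, and let $\ell_j=2^{\max(j-q,0)}$. A *$j$-box* is a box $Q\subset D$ with corners in $\ell_j\mathbb Z^d$ and side lengths in $(0,2^j]$. Its *walls* are the $2d$ hyperplanes that bound it.

Introduce a counting variable $\vartheta$. Let $\mathcal J_\lambda$ act on a monomial as $\vartheta\mathcal I_\lambda$ if $\lambda$ is present, and as the identity otherwise. Define $F_{Q,j}$ by applying to $\prod_{x\subset Q}g_x^j$ the operators $\mathcal J_\lambda$ of all carriers of level less than $j$ whose range lies in $Q$.

At level $j$, the *size* of a monomial is its degree in $\vartheta$ plus the number of present carriers of level less than $j$. A carrier *crosses* a coordinate hyperplane $H$ if $H$ meets the interior of its range. The *weight* of a monomial on $H$ is the sum of $2^{j-l}$ over the present carriers of level $l<j$ that cross $H$. The monomial is *sparse on $H$* if this weight is at most $W$.

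The table $\hat F_{Q,j}$ is the part of $F_{Q,j}$ made of the monomials that have size at most $N$ and are sparse on every wall of $Q$. The quantity we want is $\hat F_{D,J}$ at $\vartheta=1$.

*Step 2. Each table has at most $\exp(CN^{1-1/d}\nu\ln n)$ coefficients.*

A carrier of level less than $j$ that is present in $F_{Q,j}$ crosses a wall of $Q$. At most $C2^{i(d-1)}$ carriers of level $j-i$ meet $Q$ and cross a given hyperplane. Hence $CW^{1-1/d}$ of them have $2^i\le W^{1/d}$. In a sparse monomial, at most $W^{1-1/d}$ others are present, and they all satisfy $2^i\le W$.

Thus $CN^{1-1/d}$ carriers of level less than $j$ are present, chosen among $n^C$ possibilities. In addition, at most $C(r+1)$ carriers with level between $j$ and $j^*$ meet $Q$. Each carrier contributes one of $n^{C\nu}$ monomials. This proves the claim.

*Step 3. Existence of a sparse cut.*

Suppose that $Q$ projects on some coordinate axis onto an interval $[a_-,a_+]$ longer than $2^{j-1}$, where $j\ge1$. Let $\mathcal T=\ell_j\mathbb Z\cap(a_-,a_+)$, and let $H_a$ be the hyperplane orthogonal to that axis at position $a$. We claim that every monomial of size at most $N$ is sparse on $H_a$ for some $a\in\mathcal T$.

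Give a carrier of level $l$ the capped weight $\min(2^{j-l},2^j/\ell_j)$. It crosses at most $24\max(1,2^l/\ell_j)$ of the hyperplanes $H_a$. The capped weights on these hyperplanes therefore add up to at most $24N2^j/\ell_j$. Since $|\mathcal T|\ge2^{j-1}/\ell_j$, the capped weight on some $H_a$ is at most $W$.

If $j\le q$, the cap equals $2^j$ and changes no weight. If $j>q$, the cap equals $2^q>W$, so no carrier counted on this $H_a$ reaches it. In both cases, the true weight on $H_a$ is at most $W$.

*Step 4. Change of level.*

Suppose that all sides of the $j$-box $Q$ are at most $2^{j-1}$. Then $Q$ is also a $(j-1)$-box. By (S2), we obtain $F_{Q,j}$ from $F_{Q,j-1}$ by applying $\mathrm{Sub}_j$, and then $\mathcal J_\lambda$ for the carriers of level $j-1$ with range in $Q$.

These operations do not affect the carriers of level less than $j-1$. Sizes and weights on the walls can therefore only increase. Hence $\hat F_{Q,j-1}$ suffices to compute $\hat F_{Q,j}$.

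*Step 5. Gluing.*

Now let $Q$ be as in Step 3, and let $Q[a,a']$ be the slab of $Q$ between $H_a$ and $H_{a'}$. We drop the index $j$. For $\mathcal S\subset\mathcal T$, let $\Pi_{\mathcal S}$ keep the monomials that are sparse on $H_a$ for all $a\in\mathcal S$. By Step 3, on monomials of size at most $N$,
$$
\mathrm{Id}=\sum_{\emptyset\ne\mathcal S\subset\mathcal T}(-1)^{|\mathcal S|+1}\Pi_{\mathcal S}.\tag{2.1}
$$

Apply this identity to $\prod_{x\subset Q}g_x$, and consider the term indexed by $\mathcal S$. The cuts in $\mathcal S$ divide $Q$ into slabs. A carrier with range in one slab occurs in no other slab and crosses none of the walls of the slabs. It can be integrated first, which produces the product of the polynomials $F$ of the slabs.

Multiplying monomials does not decrease sizes or weights, and sparsity is imposed on every wall of every slab. We may thus replace each $F$ by the table $\hat F$. It remains to sum over $\mathcal S$ without listing its values.

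For $a\in\mathcal T$, let $\Gamma_a$ be the set of carriers of level less than $j$ that cross $H_a$ and whose range contains a cell of $Q$. Set $\Gamma_{a_+}=\emptyset$. A *pattern* at $a$ is a set $M\subset\Gamma_a$ of total weight at most $W$. For $a'<a$, patterns $M'$ at $a'$ and $M$ at $a$ are *compatible*, written $M'\sim M$, if $M'\cap\Gamma_a=M\cap\Gamma_{a'}$.

Let $\mathcal R_{a',M',a}$ be the following linear map. It keeps the monomials in which the present carriers of $\Gamma_{a'}\setminus\Gamma_a$ are exactly those of $M'\setminus\Gamma_a$. It then applies $\mathcal J_\lambda$ to the carriers of $\Gamma_{a'}\setminus\Gamma_a$ with range in $Q$. Let $\mathrm{Tr}_a$ keep the monomials of size at most $N$ that are sparse on $H_a$ and on the walls of $Q$.

For increasing $a\in\mathcal T$, define
$$
Y_{a,M}=\mathrm{Tr}_a\Big[\hat F_{Q[a_-,a]}-\sum_{a'<a}\ \sum_{M'\sim M}\mathcal R_{a',M',a}\big(Y_{a',M'}\hat F_{Q[a',a]}\big)\Big].\tag{2.2}
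$$
We claim that
$$
\hat F_Q=\mathrm{Tr}_{a_+}\sum_{a'\in\mathcal T}\sum_{M'}\mathcal R_{a',M',a_+}\big(Y_{a',M'}\hat F_{Q[a',a_+]}\big).\tag{2.3}
$$

Indeed, unrolling (2.2) gives a sum over nonempty sets $\mathcal S$, with the signs of (2.1), and over compatible sequences of patterns. The cuts crossed by a given carrier are consecutive in $\mathcal S$, and compatibility makes their patterns agree on that carrier. After the slab following the last such cut, the carrier cannot occur again. At that point its presence is checked against the patterns, and it is integrated if its range lies in $Q$.

So exactly one sequence of patterns survives for a monomial kept by $\Pi_{\mathcal S}$, and none survives otherwise. The intermediate truncations only delete monomials that would be deleted later. This proves (2.3).

Every carrier of level less than $j$ present in $Y_{a,M}$ crosses $H_a$ or a wall of $Q$. The bound of Step 2 therefore applies to $Y_{a,M}$, and also to the number of patterns.

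*Step 6. Conclusion.*

The $0$-boxes are cells, and their tables are given. Steps 4 and 5 compute every other table from tables of lower level or of smaller boxes. The cost of each such computation is polynomial in the bound of Step 2.

By (S3), a table depends, up to translation, only on three things: the level $j$, the class of $Q$ modulo $2^{j^*}\mathbb Z^d$, and the position of $\partial D$ within distance $C2^{j^*}$ of $Q$. There are at most $CJ(2^q+2^r)^{2d}\le n^C$ possibilities, and we compute each of them once. ∎

## 3. The systematic error

We now return to the network and define $\hat a_n$. We take $J=8n$ and $L=2^J$. Let $s$ and $R=2^r$ be the smallest powers of two such that $s\ge\ln^2n$ and $R\ge n^6$. We also set
$$
\mu=(8R)^{-d}n^{-4d},\qquad N_1=n\lceil\ln n\rceil^{4d+2},\qquad N_2=N_1\lceil\ln n\rceil^2,\qquad\Delta=(N_1/\mu)^2 .
$$
All these parameters except $L$, and also $\mu^{-1}$, are at most $n^C$.

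Let $\Lambda$ be the set of carriers $\lambda=(l,y)$ with $y$ in the interior of $D$. To each of them we associate the hat function
$$
\eta_\lambda(x)=\prod_{i=1}^d\big(1-2^{-l}|x_i-y_i|\big)_+ ,
$$
which belongs to $V$. We recall two classical results. The first is the optimality of the preconditioner of [6]. We state it in the discrete norm, which is equivalent to the Dirichlet norm of the multilinear interpolant.

**Lemma 3.1** ([8, 20]). *There is an integer $C_*$, depending only on $d$, such that the numbers $c_\lambda=2^{l(2-d)}/C_*$ satisfy*
$$
\Big\|\nabla\sum_{\lambda\in\Lambda}u_\lambda\eta_\lambda\Big\|^2\le\sum_{\lambda\in\Lambda}u_\lambda^2/c_\lambda
$$
*for all coefficients $u_\lambda$. Moreover, every $v\in V$ can be written as $\sum u_\lambda\eta_\lambda$ with $\sum u_\lambda^2/c_\lambda\lesssim\|\nabla v\|^2$.*

Call a point $x$ *$m$-good* if the following two properties hold:

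- every cube $Q_m(y)\subset Q_{10m}(x)$ contains an open path of diameter at least $m$;
- all open paths of diameter at least $m$ in $Q_{10m}(x)$ are connected to each other within $Q_{10m}(x)$.

**Lemma 3.2** ([1, 22]; see also [2, Section 2]). *If $p>p_c$, then $x$ fails to be $m$-good with probability at most $Ce^{-cm}$.*

Partition $\mathbb Z^d$ into *blocks* $b+\{0,\dots,s-1\}^d$, indexed by $b\in s\mathbb Z^d$. Let $b(x)$ be the block containing $x$. The block $b$ is *bad* if the point $b$ is not $s$-good. Distinct blocks that are congruent modulo $21s$ are bad independently of each other. Hence
$$
\mathbb P[\,j\text{ given blocks are all bad}\,]\le\varepsilon^j,\qquad\text{with }\varepsilon\le n^{-c\ln n}.\tag{3.1}
$$

Let $S$ be any set of blocks in $X$. Set $A_S(x)=A(x)$ if $b(x)\in S$, and $A_S(x)=\mathrm{Id}$ otherwise. Let $K$, $K_S$ and $K_1$ be the symmetric operators on $V$ associated with the energies of $A$, $A_S$ and $\mathrm{Id}$. Then $K\le K_S\le K_1$. We write $\mathcal E_S$ for the energy of $A_S$.

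For $\lambda=(l,y)$ with $l\le r$, let $O_\lambda=\mathbb Z^d\cap(y+2^l[-4,4)^d)$ and
$$
\rho_\lambda=(8R)^{-d}\,\#\{x\in O_\lambda\cap X:\ b(x)\in S\}\in[0,1].
$$
We define
$$
B=\sum_{\lambda\in\Lambda}c_\lambda\eta_\lambda\eta_\lambda^T,\qquad B_S=\sum_{\lambda\in\Lambda,\ l<r}\rho_\lambda c_\lambda\eta_\lambda\eta_\lambda^T,\qquad H_{S,i}=(I-B_SK_S)^iB_S .
$$
Our preconditioner is
$$
T_S(w)=B+\sum_{i\ge0}w^iH_{S,i}.\tag{3.2}
$$
The series is the inner iteration. It only uses hat functions close to $S$, and it only reads the conductances in $S$.

Lemma 3.1 gives $B_S\le B\le K_1^{-1}$. Write $B_S=PP^T$, where $P\theta=\sum(\rho_\lambda c_\lambda)^{1/2}\theta_\lambda\eta_\lambda$, and put $M_S=P^TK_SP$. Then $0\le M_S\le1$ and $H_{S,i}=P(1-M_S)^iP^T$. Consequently,
$$
0\le H_{S,i}\le K_1^{-1},\qquad T_S(1-\mu)=B+P\big(\mu+(1-\mu)M_S\big)^{-1}P^T.\tag{3.3}
$$
Since $M_S\le\mu+(1-\mu)M_S$ and $K\le K_S$, we obtain, for all $\omega$ and all $S$,
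$$
0\le K^{1/2}\,T_S(1-\mu)\,K^{1/2}\le2.\tag{3.4}
$$

Let $f\in V$ be given by $\langle f,v\rangle=\mathcal E(h,v)$ for $v\in V$. Define the numbers $\beta_{k,i}$ by
$$
L^{-d}\big\langle f,(T_S(w)K)^kT_S(w)f\big\rangle=\sum_{i\ge0}w^i\beta_{k,i}(\omega,S).
$$
For $t\in[0,1]$, let $S_t$ be the set obtained by keeping each bad block of $X$ independently with probability $t$. The expectation below is a polynomial in $t$, and we name its coefficients:
$$
\mathbb E[\beta_{k,i}(\omega,S_t)]=\sum_{j\ge0}\gamma_{k,i,j}\,t^j .
$$
Finally, define $\pi_k$ by $\sum_{k<N_1}\pi_k z^{k+1}=1-(1-z/2)^{N_1}$, so that $\sum|\pi_k|\le2^{N_1}$. Our approximation is
$$
\hat a_n=\mathbb E[\omega_e]-\sum_{k<N_1}\ \sum_{i\le\Delta}\ \sum_{j\le N_2}\pi_k(1-\mu)^i\gamma_{k,i,j}.\tag{3.5}
$$

**Theorem 3.3.** *Under (H1) and (H2), we have $|\hat a_n-a_{\rm hom}|\lesssim2^{-2n}$.*

The key input is a lower bound that complements (3.4).

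**Proposition 3.4.** *There is an event $\mathcal G$ with $\mathbb P[\mathcal G^c]\lesssim e^{-cn^2}$ on which the following holds. If $S=S_1$ is the set of all bad blocks in $X$, then for all $u\in V$,*
$$
\mathcal E(u)\lesssim(\ln n)^{4d+1}\,\langle Ku,T_S(1-\mu)Ku\rangle .
$$

We first deduce the theorem from the proposition.

*Proof of Theorem 3.3.* We estimate four errors in turn.

*Step 1. The finite volume.*

Let $\chi$ be the corrector in direction $\mathbf e_1$ on the infinite cluster $\mathcal C_\infty$. The function $h+\chi$ is harmonic on $\mathcal C_\infty$, and its gradient is stationary. Dario [9, Theorem 1] proved that, for every $k\geq 1$,
$$
\mathbb E\big[|\chi(x)-\chi(y)|^k\mathbf 1_{x,y\in\mathcal C_\infty}\big]\le C_k\ln^{k/2}(2+|x-y|).
$$
Normalize $\chi$ to vanish at some point of $\mathcal C_\infty\cap D$, if there is one. On each finite cluster, choose a point $x_0$ and set $\chi=h(x_0)-h$. The diameters of finite clusters have exponential tails [25, Chapter 8]. Bounding the maximum by a sum of high moments, we see that $Z=\max_D|\chi|$ satisfies $\mathbb E[Z^2]\lesssim L^{1/2}$.

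The function $\tilde h=h+\chi$ minimizes $\mathcal E$ on $\tilde h+V$. By stationarity, $a=L^{-d}\mathbb E[\mathcal E(\tilde h)]$ does not depend on $L$. On $D$, the functions $h$ and $\tilde h-\chi\mathbf 1_{\partial D}$ differ by an element of $V$. The triangle inequality thus gives
$$
\big|(L^da_L)^{1/2}-\mathcal E(\tilde h)^{1/2}\big|\le\mathcal E(\chi\mathbf 1_{\partial D})^{1/2}\lesssim L^{(d-1)/2}Z .
$$
Taking $L^2(\mathbb P)$ norms shows that $a=a_{\rm hom}$ and that
$$
|\mathbb E[a_L]-a_{\rm hom}|\lesssim L^{-1/4}=2^{-2n}.
$$

*Step 2. The outer iteration.*

Let $u^*\in V$ be an $\mathcal E$-orthogonal projection of $h$ on $V$. Then $Ku^*=f$ and $L^da_L=\mathcal E(h)-\mathcal E(u^*)$. Moreover, $\mathcal E(u^*)\le\mathcal E(h)\le L^d$.

Let $T=T_{S_1}(1-\mu)$. Since $\langle f,(TK)^kTf\rangle=\mathcal E(u^*,(TK)^{k+1}u^*)$, we have
$$
L^{-d}\mathcal E(h)-\sum_{k<N_1}\sum_{i\ge0}\pi_k(1-\mu)^i\beta_{k,i}(\omega,S_1)=a_L+L^{-d}\mathcal E\big(u^*,(I-TK/2)^{N_1}u^*\big).\tag{3.6}
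$$
The operator $TK$ is self-adjoint for $\mathcal E$ on $V/\ker K$. By (3.4), its spectrum lies in $[0,2]$, so the last term of (3.6) lies in $[0,1]$.

On $\mathcal G$, the spectrum is bounded below by $c(\ln n)^{-4d-1}$, and this term is at most $e^{-cn\ln n}$. Its expectation is therefore $O(2^{-2n})$. We also have $L^{-d}\mathbb E[\mathcal E(h)]=\mathbb E[\omega_e]$.

*Step 3. The inner iteration.*

By (3.3), each coefficient of the series $T_S(w)K$ has norm at most $2$ for $\mathcal E$. Hence $|\beta_{k,i}|\le(2i+2)^{N_1}$ for $k<N_1$. For $i>\Delta$, we have $\mu i\ge N_1\sqrt i$, and so $(8i+8)^{N_1}\le e^{\mu i/2}$. The terms with $i>\Delta$ in (3.6) thus contribute at most
$$
2^{-N_1}\sum_{i>\Delta}e^{-\mu i/2}\lesssim2^{-2n}.
$$

*Step 4. The number of bad blocks.*

Fix $k<N_1$ and $i\le\Delta$. We view $\nabla$ as a map from $V$ to functions on the $dL^d$ edges issued from $X$. Put $G_m=\nabla(\mathbf 1_{m=0}B+H_{S,m})\nabla^T$. Then
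$$
\beta_{k,i}=L^{-d}\sum_{i_0+\dots+i_k=i}\big\langle A\nabla h,\ G_{i_0}AG_{i_1}\cdots AG_{i_k}A\nabla h\big\rangle .\tag{3.7}
$$

The matrix $\nabla B\nabla^T$ is deterministic. Each level contributes $O(1)$ to its absolute row sums, which are therefore at most $CJ$.

By (3.3), the entries of $\nabla H_{S,m}\nabla^T$ are at most $1$ in absolute value. For $m\le\Delta$, the $(e,e')$ entry vanishes if $e$ and $e'$ are farther apart than $C\Delta R\le n^C$. It depends on $S$ only through the blocks within that distance of $e$.

Expand (3.7) in matrix entries, separating the contributions of $B$ and $H$. This writes $\beta_{k,i}$ as a sum of functions $\beta(\omega,S)$ whose supremum norms add up to at most $n^{CN_1}$. Each $\beta$ depends on $S$ only through $S\cap Y$, for a deterministic set $Y$ of at most $n^C$ blocks.

Möbius inversion gives
$$
\mathbb E[\beta(\omega,S_t)]=\sum_{S\subset Y}t^{|S|}\,\mathbb E\Big[\mathbf 1_{\{\text{all blocks of }S\text{ are bad}\}}\sum_{S'\subset S}(-1)^{|S\setminus S'|}\beta(\omega,S')\Big].
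$$
By (3.1), it follows that
$$
|\gamma_{k,i,j}|\le n^{CN_1}(2n^C\varepsilon)^j\le n^{CN_1}4^{-j}.
$$
Since $N_2\ge N_1\ln^2n$, omitting the terms with $j>N_2$ at $t=1$ changes the result by $O(2^{-2n})$. Together with Steps 1–3, this proves the theorem. ∎

*Proof of Proposition 3.4.* We modify $u$ by an element of $\ker K$. We then split the result into two parts, one for each term of (3.2).

*Step 1. The event $\mathcal G$.*

Let $\mathcal G$ be the event that every lattice point of $D$ is $n^2$-good, and that every cube $O_\lambda$ of level $r$ meets at most $n^2$ bad blocks of $X$. By Lemma 3.2 and (3.1),
$$
\mathbb P[\mathcal G^c]\lesssim L^de^{-cn^2}+L^d\big((8R)^d\varepsilon\big)^{n^2}\lesssim e^{-c'n^2}.
$$
From now on, we work on $\mathcal G$.

*Step 2. Modification of $u$ on finite clusters.*

Call an open cluster *anchored* if it contains a vertex outside the interior of $D$, and *floating* otherwise. Adding constants on floating clusters changes $u$ by an element of $\ker K$. Choose a root in each floating cluster, and proceed in two rounds.

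1. On each floating cluster of diameter at least $s$, add the constant that makes the value at the root equal to the value at a nearest vertex of an anchored cluster.
2. On each remaining floating cluster, do the same with a nearest vertex of a cluster that is anchored or has diameter at least $s$.

We call these nearest vertices *targets*, and denote the resulting function by $\tilde u$. We claim that
$$
\sum_{x\in X:\ b(x)\notin S}|\nabla\tilde u(x)|^2\lesssim s^{2d}\mathcal E(u),\qquad\|\nabla\tilde u\|^2\lesssim n^{4d}\mathcal E(u).\tag{3.8}
$$

Let $x$ be $m$-good, and let $\Sigma$ be the sum of $|u(y)-u(y')|$ over the open edges of $Q_{10m}(x)$. The open paths of diameter at least $m$ in this cube lie in one component $\mathcal K$ of its open edges. The oscillation of $\tilde u$ on $\mathcal K$ is at most $\Sigma$. We shall use the following observation.

$(*)$ *If $y\in Q_{5m}(x)$ lies in a cluster that is anchored or has diameter at least $m$, then $\tilde u(y)$ is within $2\Sigma$ of a value taken by $\tilde u$ on $\mathcal K$.*

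Indeed, if the diameter is at least $m$, then $y\in\mathcal K$. Otherwise the cluster lies in $Q_{6m}(x)$ and contains a vertex outside the interior of $D$, so $|\tilde u(y)|\le\Sigma$. In this case $Q_{10m}(x)$ contains a cube $Q_m(y')$ disjoint from the interior of $D$. That cube meets $\mathcal K$, so $\tilde u$ vanishes somewhere on $\mathcal K$.

First take $m=s$, and let $x$ index a block that is not bad. A vertex of $Q_s(x)$ not covered by $(*)$ lies in a floating cluster of diameter less than $s$. The root of that cluster is in $Q_{2s}(x)$. By goodness, its target is in $Q_{3s}(x)$, and $(*)$ applies to the target. Hence $\tilde u$ oscillates by at most $C\Sigma$ on $Q_s(x)$. By the Cauchy–Schwarz inequality and (H2), $\Sigma^2$ is at most $Cs^d$ times the energy of $u$ in $Q_{10s}(x)$. Summing over blocks gives the first bound in (3.8).

Now take $m=n^2$. The components $\mathcal K$ associated with neighboring points of $D$ intersect, and those associated with boundary points leave the interior of $D$. Therefore every cluster of diameter at least $m$ is anchored. It follows that floating clusters have diameter less than $m$, and that each target is within distance $m$ of its root.

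Start from a vertex of $Q_m(x)$, with $x\in X$. After at most two passages from a vertex to its root and then to the target, we reach a vertex of an anchored cluster in $Q_{5m}(x)$. Each passage changes $\tilde u$ by at most $\Sigma$. By $(*)$, the oscillation of $\tilde u$ on $Q_m(x)$ is at most $C\Sigma$. The second bound in (3.8) follows as before.

*Step 3. Multilevel decomposition.*

For $l\le r$, let $u^{(l)}$ be the combination of the level-$l$ hat functions of $\Lambda$ whose coefficient at $y$ is the average of $\tilde u$ on $y+\{0,\dots,2^l-1\}^d$. Then $u^{(0)}=\tilde u$. The difference $u^{(l)}-u^{(l+1)}$ is a combination of level-$l$ hat functions, so
$$
\tilde u=u^{(r)}+\sum_{\lambda\in\Lambda,\ l<r}v_\lambda\eta_\lambda .
$$

Each $v_\lambda$ is a convex combination of differences between averages of $\tilde u$ on cubes of side $2^l$ or $2^{l+1}$ contained in $O_\lambda$. At a node of $\partial D$, we interpret the coefficient $0$ as the average on an adjacent cube where $\tilde u$ vanishes. The $\ell^1$ Poincaré inequality gives
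$$
v_\lambda^2/c_\lambda\lesssim2^{-ld}\Big(\sum_{O_\lambda}|\nabla\tilde u|\Big)^2\lesssim\sum_{O_\lambda}|\nabla\tilde u|^2 .\tag{3.9}
$$

The same argument applies to differences between neighboring coefficients of $u^{(r)}$. We split each sum according to whether $b(x)\in S$. On $\mathcal G$, at most $n^2s^d$ points of a level-$r$ cube $O_\lambda$ satisfy $b(x)\in S$. Thus, by (3.8) and $R\ge n^6$,
$$
\|\nabla u^{(r)}\|^2\lesssim\sum_{\lambda:\,l=r}R^{-d}\Big(\sum_{O_\lambda}|\nabla\tilde u|\Big)^2\lesssim\Big(s^{2d}+\frac{n^2s^d}{R^d}\,n^{4d}\Big)\mathcal E(u)\lesssim s^{2d}\mathcal E(u).\tag{3.10}
$$

We now write $\tilde u=u_1+u_2$, where
$$
u_1=u^{(r)}+\sum_{\rho_\lambda=0}v_\lambda\eta_\lambda,\qquad u_2=\sum_{\rho_\lambda>0}v_\lambda\eta_\lambda .
$$
If $\rho_\lambda=0$, the sum in (3.9) involves no block of $S$. By Lemma 3.1, (3.8) and (3.10), we can therefore write $u_1=\sum u_\lambda\eta_\lambda$ with
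$$
\|\nabla u_1\|^2\le\sum u_\lambda^2/c_\lambda\lesssim rs^{2d}\mathcal E(u).\tag{3.11}
$$

If $\rho_\lambda>0$, then $\rho_\lambda\ge(8R)^{-d}$. By (3.8) and (3.9), we have $u_2=P\theta$ with
$$
\mu|\theta|^2\lesssim\mu(8R)^d\,r\,n^{4d}\mathcal E(u)=r\,\mathcal E(u).\tag{3.12}
$$
Finally, $A_S=A$ on the blocks of $S$, so (3.8) gives $\mathcal E_S(\tilde u)\lesssim s^{2d}\mathcal E(u)$. Hence
$$
\langle\theta,M_S\theta\rangle=\mathcal E_S(u_2)\le2\mathcal E_S(\tilde u)+2\|\nabla u_1\|^2\lesssim rs^{2d}\mathcal E(u).\tag{3.13}
$$

*Step 4. Conclusion.*

Since $\tilde u-u\in\ker K$, we have
$$
\mathcal E(u)=\sum_\lambda u_\lambda\langle Ku,\eta_\lambda\rangle+\langle P^TKu,\theta\rangle .
$$
By (3.3) and the Cauchy–Schwarz inequality,
$$
\mathcal E(u)^2\le\langle Ku,T_S(1-\mu)Ku\rangle\Big(\sum u_\lambda^2/c_\lambda+\mu|\theta|^2+\langle\theta,M_S\theta\rangle\Big).
$$
By (3.11)–(3.13), the last factor is at most $Crs^{2d}\mathcal E(u)\lesssim(\ln n)^{4d+1}\mathcal E(u)$. ∎

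## 4. The cost of the approximation

**Theorem 4.1.** *Under (H1) and (H3), the number $\hat a_n$ can be computed to within $2^{-2n}$ in $\exp(Cn^{1-1/d}(\ln n)^{8d+7})$ bit operations.*

Theorem 1.1 follows from Theorems 3.3 and 4.1.

The proof uses the supersymmetric representation of sums over paths, which goes back to McKane and to Parisi and Sourlas [21]; see [7]. Consider a finite set of *nodes*. Give each node two commuting variables $\phi,\bar\phi$ and two anticommuting variables $\psi,\bar\psi$. We integrate a node by the rules
$$
\phi^a\bar\phi^{\,b}\mapsto a!\,\mathbf 1_{a=b},\qquad 1,\ \psi\bar\psi\mapsto1,\qquad\psi,\ \bar\psi\mapsto0,
$$
applied multiplicatively to its commuting and anticommuting parts.

**Lemma 4.2.** *Let $G$ be a matrix, and let $\mathsf f,\mathsf g$ be vectors, indexed by the nodes and with nilpotent entries. Then*
$$
\mathcal I\exp\big(\bar\phi\cdot G\phi+\bar\psi\cdot G\psi+\sigma\,\bar\phi\cdot\mathsf f+\sigma\,\mathsf g\cdot\phi\big)=\exp\big(\sigma^2\,\mathsf g\cdot(I-G)^{-1}\mathsf f\big).
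$$

*Proof.* The rule for $\phi$ gives the moments of a standard complex Gaussian variable. The commuting variables thus produce the right-hand side divided by $\det(I-G)$. The anticommuting variables produce $\sum_I(-1)^{|I|}\det G_{I,I}=\det(I-G)$, where $I$ runs over the sets of nodes. ∎

*Proof of Theorem 4.1.* We express the numbers $\gamma_{k,i,j}$ in the form required by Theorem 2.1.

*Step 1. The variables.*

We use the coefficient ring
$$
\mathbb A=\mathbb Q[z,w_1,w_2,\sigma,t]\big/\big(z^{N_1+2},\,w_1^{\Delta+N_1+1},\,w_2^{\Delta+1},\,\sigma^3,\,t^{N_2+1}\big),
$$
which has dimension at most $n^C$.

Each carrier $\lambda\in\Lambda$ holds an *outer* node, also denoted by $\lambda$. If $l<r$, it holds in addition two *inner* nodes $\lambda^-$ and $\lambda^+$.

The carrier $(\log_2s,b)$ also holds the following commuting variables:

- for each edge $e$ issued from the block $b$, the variables $\omega_e$ and $o_e$, which are integrated according to the law of $(\omega_e,\mathbf 1_{\omega_e>0})$;
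- a variable $\tau_b$, which is integrated by $\tau_b^a\mapsto t$ for $a\ge1$.

Thus $\nu\le Cs^d$.

The indicator that $b$ is bad is a multilinear polynomial in the variables $o_e$ of $Q_{10s}(b)$. It can be computed in time $\exp(Cs^d)$ by listing the configurations. Let $\zeta_b$ be the product of this polynomial and $\tau_b$. Then $\zeta_b$ represents the indicator of $b\in S_t$, and we write
$$
A_S(x)=\mathrm{Id}+\zeta_{b(x)}\big(A(x)-\mathrm{Id}\big).
$$

*Step 2. The local factors.*

With sums over $\Lambda$, set
$$
U'=\sum_{l<r}c_\lambda\phi_{\lambda^-}\eta_\lambda,\qquad\bar U'=\sum_{l<r}\bar\phi_{\lambda^+}\eta_\lambda,
$$
$$
U=U'+\sum_{l\le j}c_\lambda\phi_\lambda\eta_\lambda,\qquad\bar U=\bar U'+\sum_{l\le j}\bar\phi_\lambda\eta_\lambda .
$$
Define $\Psi',\bar\Psi',\Psi,\bar\Psi$ in the same way from the anticommuting variables. Let $g_x^j=\exp(\mathcal A^j_x)$, where
$$
\begin{aligned}
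\mathcal A_x^j={}&z\Big[(\nabla\bar U+\sigma\mathbf e_1)\cdot A(\nabla U+\sigma\mathbf e_1)+\nabla\bar\Psi\cdot A\nabla\Psi\Big](x)\\
&+w_2\Big[\nabla\bar U'\cdot A_S\nabla U'+\nabla\bar\Psi'\cdot A_S\nabla\Psi'\Big](x)\\
&+w_1(8R)^{-d}\zeta_{b(x)}\sum_{l<r,\ O_\lambda\ni x}\big(\bar\phi_{\lambda^-}\phi_{\lambda^+}+\bar\psi_{\lambda^-}\psi_{\lambda^+}\big).
\end{aligned}\tag{4.1}
$$

The locality in (S1), and property (S3), hold by construction. The degree bound in (S1) holds because every term of (4.1) contains $z$, $w_1$ or $w_2$. Property (S2) follows from the refinement identity
$$
\eta_{(j,y)}=\sum_{y'}\eta_{(j,y)}(y')\,\eta_{(j-1,y')},
$$
since the outer variables enter (4.1) only through $U,\bar U,\Psi,\bar\Psi$. Each $g_x^0$ involves $O(rs^d)$ variables, so it can be computed in time $\exp(\ln^Cn)$.

*Step 3. Identification of the integral.*

Fix $\omega$ and $S$, and apply Lemma 4.2 to $\prod_xg_x^J$. The inverse $(I-G)^{-1}$ is a sum over paths of nodes. Cut each path at its steps that carry a factor $z$. Each piece is of one of two kinds:

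- a single outer node, and these pieces add up to $B$;
- a sequence $\lambda_0^-\lambda_0^+\cdots\lambda_i^-\lambda_i^+$ of inner nodes, and these pieces add up to $w_1^{i+1}w_2^i(B_SK_S)^iB_S$.

Consequently, the coefficient of $\sigma^2$ in $\mathcal I\prod_xg_x^J$ equals
$$
\mathbb E\Big[z\,\mathcal E(h)+\sum_{k<N_1}z^{k+2}\langle f,(\tilde TK)^k\tilde Tf\rangle\Big],\qquad\tilde T=B+\sum_{i\ge0}w_1^{i+1}w_2^i(B_SK_S)^iB_S,\tag{4.2}
$$
with $S=S_t$.

The substitution $w_1=(1-w)^{-1}$, $w_2=-w$ turns $\tilde T$ into $T_S(w)$. In (4.2), the degree in $w_1$ exceeds the degree in $w_2$ by at most $N_1$. The truncations defining $\mathbb A$ therefore retain all the numbers $\gamma_{k,i,j}$ used in (3.5). These can be recovered from (4.2) with $n^C$ operations.

*Step 4. Only sparse monomials contribute.*

Consider a product of terms of (4.1) whose integral is nonzero in $\mathbb A$. It contains at most $N_1+1$ terms with a factor $z$, and each involves at most three carriers. It also contains at most $N_2$ distinct variables $\tau_b$. Call the corresponding blocks *active*.

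In the terms with a factor $w_1$ or $w_2$, the conductance variables come with a factor $\tau_b$. They are therefore attached to blocks within distance $10s$ of an active block.

Suppose that an inner node $\lambda^-$ occurs. Since the integral is nonzero, one of its barred variables occurs, and these appear only in the last line of (4.1). The same holds for $\lambda^+$ and its unbarred variables. In both cases, $O_\lambda$ meets an active block. Each block meets at most $C(s^d+r)$ such cubes.

Altogether, at most $N:=N_2s^{d+1}\le Cn(\ln n)^{6d+6}$ carriers are present. Thus
$$
\mathcal I\prod_xg_x^J=\mathcal I\,\Pi_N\prod_xg_x^J .
$$
Since $\nu\le C(\ln n)^{2d}$, Theorem 2.1 computes this element with $\exp(Cn^{1-1/d}(\ln n)^{8d+7})$ operations in $\mathbb A$.

*Step 5. Precision.*

Each rational coefficient that occurs is a sum of at most $\exp(n^C)$ products of at most $n^C$ factors. Each factor is one of the following: a value of a hat function at a lattice point, a number $c_\lambda$, a power of two with exponent at most $n^C$ in absolute value, an integer with $n^C$ digits, the inverse of the factorial of an integer at most $n^C$, or a moment of the law of order at most $n^C$. Here we count $p$ as a moment.

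In particular, $\hat a_n$ is a polynomial of degree at most $n^C$ in these moments. The absolute values of its coefficients add up to at most $\exp(n^C)$. Rounding the moments to $n^{C'}$ binary digits thus changes $\hat a_n$ by less than $2^{-2n}$, and (H3) provides these digits in polynomial time.

After rounding, the numbers in the tables have a common denominator, and their numerators and denominators have polynomially many digits. Exact rational arithmetic therefore multiplies the cost by a polynomial in $n$. ∎

## 5. Comments

The algorithm uses no information on $p_c$ or on the correlation length. For Bernoulli percolation, we may keep $p$ as a formal variable. A monomial with $N$ carriers involves at most $dNs^d$ edges. We thus obtain, at the same cost, a single polynomial $\mathcal P_n\in\mathbb Q[p]$ of degree at most $n\ln^Cn$ such that
$$
|\mathcal P_n(p)-a_{\rm hom}(p)|\le2^{-n}\qquad\text{for every }p>p_c\text{ and all }n\ge n_0(p).
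$$

We finally compare the method with those of [13, 19]. They average over samples, so the central limit theorem limits their accuracy. Here the average over the medium is computed algebraically, and that limitation disappears. On the other hand, the sampling methods have small prefactors, and that of [19] does not require the law. Theorem 1.1 is an asymptotic statement. Its constants are large, and we do not claim that the algorithm is competitive at practical accuracies.

We have not estimated $n_0$ as $p$ decreases to $p_c$, so the result says nothing about critical exponents. We do not claim that the exponent $1-1/d$ is optimal. The gap between $0$ and $\alpha$ in (H2) is used in (3.8) and in the corrector estimate of [9]. Laws whose positive values accumulate at $0$ are not covered.
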